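\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\la{\langle}
\def\ra{\rangle}
\def\e{\varepsilon}
\def\A{{\mathcal A}}
\def\one{{\bf 1}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}
\title[The Gurevich--Pitaevskii problem for Benjamin--Ono]{The Gurevich--Pitaevskii problem for the Benjamin--Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a solution of the Benjamin--Ono equation with a smooth step--like datum develops, for large times, either the dispersive shock wave predicted by Whitham's modulation theory or a rarefaction wave, according to the sign of the step. The phase of the shock wave is determined.
\end{abstract}

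\maketitle

\tableofcontents

\section{Introduction}
\subsection{The Benjamin--Ono equation with step--like data}
The equation
\begin{equation}\label{BO}
\partial_tu=\partial_x(|D|u-u^2)\ ,\qquad D:=-i\partial_x\ ,
\end{equation}
goes back to the works of Benjamin \cite{B} and Ono \cite{O} on internal waves in deep water. We are concerned with real solutions on the line which connect two different constant states. They describe undular bores, such as the morning glory clouds \cite{PS}. The equation is invariant under $u\mapsto u(t,x-2ct)+c$ and $u\mapsto u(-t,-x)$. Hence, provided both time directions are studied, we may normalize the initial datum by
\begin{equation}\label{data}
u_0'\in \mathcal S(\R)\ ,\qquad u_0(-\infty)=a>0\ ,\qquad u_0(+\infty)=0\ .
\end{equation}
For such functions, $|D|u$ means the Hilbert transform of $\partial_xu$. We write $H^\infty$ for the intersection of the Sobolev spaces $H^n(\R)$.

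\begin{theorem}[Iorio--Linares--Scialom, 1998 \cite{ILS}]\label{wp}
If $u_0$ is real and satisfies \eqref{data}, then \eqref{BO} has a unique solution such that $u(0)=u_0$ and $u-u_0\in C(\R,H^\infty)$.
\end{theorem}

Throughout the paper, $u$ denotes this solution. We want to describe it as $t\to\pm\infty$.

\subsection{The Gurevich--Pitaevskii problem}
Using Whitham's modulation theory, Gurevich and Pitaevskii \cite{GP} predicted that the KdV flow turns a downward step into an expanding zone of modulated periodic oscillations, now called a dispersive shock wave. For KdV, this picture has been justified by inverse scattering methods, see \cite{Kh}, \cite{V}, \cite{EGKT}. For \eqref{BO}, the modulation equations were found by Dobrokhotov and Krichever \cite{DK}. They were solved for a step by Matsuno \cite{Ma} and by Jorge, Minzoni and Smyth \cite{JMS}, with the following outcome. For $0<v<a$, set
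$$b:=a-v\ ,\qquad r:=\sqrt{\frac va}\ ,\qquad Q(v,\theta):=\frac{b\,(1-r^2)}{1+r^2-2r\cos\theta}\ .$$
For fixed $v$, the function $Q\big(v,b((a+v)t-x)\big)$ is a periodic travelling wave of \eqref{BO}. The prediction is that, as $t\to+\infty$, $u$ resembles a translate of this wave near $x=2tv$, and resembles the constants $a$ and $0$ in the regions $x<0$ and $x>2at$.

To our knowledge, this prediction has not been proved for any datum. The inverse scattering transform for \eqref{BO} is not fully justified even for large decaying data, see the survey \cite{GGM2}. On the other hand, for decaying data, the explicit formula of G\'erard \cite{G} has led to soliton resolution \cite{GGM1}, \cite{PT} and to the weak zero dispersion limit \cite{G2}. The results closest to ours are those of Blackstone, Gassot, G\'erard and Miller \cite{BGGM} and of Blackstone, Miller and Mitchell \cite{BMM}, who obtain strong small dispersion asymptotics, involving modulated periodic waves, for a fixed rational decaying datum. Our problem can be rescaled into a small dispersion problem, but the rescaled datum does not decay and has a jump at the scale of the dispersion, so these results do not apply.

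\subsection{The dispersive shock wave}
Our main result proves the prediction for all data satisfying \eqref{data}. Set
$$\kappa=\kappa(v):=\frac1{2\pi}\log\frac{a-v}{v}\ .$$

\begin{theorem}\label{shock}
There exists a continuous function $\delta:(0,a)\to\R$, depending on $u_0$, such that the phase
$$\Theta(t,v):=t(a-v)^2+\kappa(v)\log t+\delta(v)$$
has the following properties as $t\to+\infty$.
\begin{enumerate}
\item[(i)] For every compact set $J\subset(0,a)$ and every $\gamma>0$,
$$\sup_{v\in J}\big|u(t,2tv)-Q(v,\Theta(t,v))\big|=O(t^{-1/2+\gamma})\ .$$
\item[(ii)] Define $u^{\rm GP}(t,2tv)$ to be $a$ for $v\leq0$, $Q(v,\Theta(t,v))$ for $0<v<a$, and $0$ for $v\geq a$. Then
$$\int_\R\big|u(t,2tv)-u^{\rm GP}(t,2tv)\big|^2\,dv\longrightarrow0\ .$$
\end{enumerate}
\end{theorem}

\begin{remark}
Leading order modulation theory only gives the first term of $\Theta$, which is not enough for a pointwise statement. The logarithmic term depends on the datum only through $a$. The function $\delta$ is given in \eqref{delta} below, in terms of a scattering coefficient of the Lax operator of $u_0$.
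\end{remark}

\subsection{The rarefaction wave}
In the other time direction, or equivalently for an upward step and $t\to+\infty$, the oscillations disappear.

\begin{theorem}\label{fan}
For every compact set $J\subset(0,a)$ and every $\gamma>0$,
$$\sup_{v\in J}|u(t,2tv)-v|=O(|t|^{-1/2+\gamma})\qquad\text{as }t\to-\infty\ .$$
\end{theorem}

\subsection{The Lax pair and the explicit formula}
Let $L^2_+$ be the Hardy space of the upper half plane $\C_+$, let $\Pi:L^2(\R)\to L^2_+$ be the orthogonal projector, and set $H^n_+:=H^n\cap L^2_+$ and $T_hf:=\Pi(hf)$. The Lax pair of \eqref{BO} is
$$L_u:=D-T_u\ ,\qquad B_u:=i(T_{|D|u}-T_u^2)\ ,$$
where $L_u$ is selfadjoint with domain $H^1_+$. Let $G$ be the adjoint of the multiplication by the variable on $L^2_+$. It acts as $i\partial_\xi$ on Fourier transforms restricted to $\xi>0$. The key idea of \cite{G} is that the Lax flow conjugates $G$ to $G-2tL_{u_0}$. The resulting formula involves $\Pi u_0$, which is not defined for a step, so we shall use the following variant. For $z\in\C_+$, we denote by $u(t,z)$ the Poisson integral of the bounded function $u(t)$.

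\begin{theorem}\label{formula}
Let $t\in\R$ and $z=x+i\eta\in\C_+$. The solutions $k\in L^2_+$ of
\begin{equation}\label{eig}
(G-2tL_{u_0})k=\overline z\,k\ ,
\end{equation}
understood in the sense of distributions on $\xi>0$, form a complex line contained in $H^\infty_+$. For every nonzero solution,
$$u(t,z)=\frac1{2\eta}-\frac{\la L_{u_0}k\vert k\ra}{\|k\|^2}\ .$$
\end{theorem}

Explicit formulae on a nonzero background were obtained for the Calogero--Moser derivative NLS equation in \cite{Ch}, \cite{Sun}.

\subsection{Organization of the paper}
In Section \ref{s:formula}, we prove Theorem \ref{formula}, and we show that an approximate solution of \eqref{eig} is close to an exact one. It then suffices to build a good approximate solution. Near the step, it is given by a generalized eigenfunction of $L_{u_0}$, constructed in Section \ref{s:scatt}. At distance of order $|t|$ from the step, it is given by a Wiener--Hopf factorization. The two pieces are matched in Sections \ref{s:shock} and \ref{s:fan}, where Theorems \ref{shock} and \ref{fan} are proved. Section \ref{s:final} lists some questions which we leave open.

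\section{Proof of the explicit formula}\label{s:formula}
From now on, our operators act on functions of a variable $y$, and $x$ is the point where $u$ is observed. We write $\hat f(\xi)=\int e^{-i\xi y}f(y)\,dy$, and we call the support of $\hat f$ the spectrum of $f$. The norm of $L^2(\R)$ is $\|\cdot\|$. For a tempered distribution $f$, we set
$$\|f\|_\pm:=(2\pi)^{-1/2}\|\hat f\|_{L^2(\pm\xi>0)}\in[0,+\infty]\ .$$
Let $\mathcal C:=\{f:\hat f\in C_c^\infty(0,+\infty)\}$. Equation \eqref{eig} says that $k$ is orthogonal to $(y-2tL_{u_0}-z)\mathcal C$, or equivalently that
$$\big\|\big(y-\overline z-2t(D-u_0)\big)k\big\|_+=0\ .$$

\begin{lemma}\label{W}
There exist unitary operators $W(t)$ on $L^2_+$, mapping $H^\infty_+$ onto itself, such that $L_{u(t)}W(t)=W(t)L_{u_0}$ and
$$\forall f\in\mathcal C\ ,\qquad y\,W(t)f=W(t)(y-2tL_{u_0})f\ .$$
\end{lemma}

We first deduce Theorem \ref{formula}. Since $y-2tL_{u_0}$ is symmetric on $\mathcal C$,
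\begin{equation}\label{lower}
\forall f\in\mathcal C\ ,\qquad\|(y-2tL_{u_0}-z)f\|\geq\eta\|f\|\ .
\end{equation}
The same bound holds with $\theta u_0$ in place of $u_0$, for $0\le\theta\le1$. Therefore the codimension of the closure of the range does not depend on $\theta$. For $\theta=0$, the orthogonal of the range is spanned by the function with Fourier transform $\one_{\xi>0}e^{-i\overline z\xi-it\xi^2}$. So the solutions of \eqref{eig} form a line.

Set $k_z(y):=(y-\overline z)^{-1}$, so that $\la f\vert k_z\ra=2i\pi f(z)$ for $f\in L^2_+$. By Lemma \ref{W}, $W(t)^*k_z\in H^\infty_+$ solves \eqref{eig}. Hence
$$\frac{\la L_{u_0}k\vert k\ra}{\|k\|^2}=\frac{\la (D-u(t))k_z\vert k_z\ra}{\|k_z\|^2}=\frac1{2\eta}-u(t,z)\ ,$$
because $|\hat k_z|=2\pi e^{-\eta\xi}\one_{\xi>0}$ and $|k_z|^2/\|k_z\|^2$ is the Poisson kernel.\qed

\begin{proof}[Proof of Lemma \ref{W}]
For real $u\in H^\infty$, the Lax equation \cite[Theorem 2]{G} is the identity
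$$[B_u,L_u]=-T_{\partial_y(|D|u-u^2)}\ .$$
It extends to our step--like functions, as an identity between forms on $H^1_+$. Indeed, the truncations $\varphi(y/n)u$, with $\varphi\in C_c^\infty$ equal to $1$ near $0$, converge to $u$ boundedly and pointwise, and their derivatives converge in $H^\infty$. The operator $B_{u(t)}$ is antiselfadjoint, bounded on every $H^n_+$, and continuous in $t$. So the solution of $U'=B_{u(t)}U$, $U(0)={\rm Id}$, is unitary, is invertible on every $H^n_+$, and satisfies $L_{u(t)}U(t)=U(t)L_{u_0}$.

Set $W(t):=U(t)e^{itL_{u_0}^2}$. On $H^\infty_+$, we have $W'=\widetilde B_{u(t)}W$, where
$$\widetilde B_u:=B_u+iL_u^2=iD^2-2iDT_u+2i\,(\Pi Du)\ ,$$
the last term being a multiplication operator. This is the form of the Lax pair used in \cite{KLV}. For $\tau>0$, consider the bounded holomorphic function on $\C_+$
$$m(y):=\frac y{1-i\tau y}=\frac i\tau+\frac{\tau^{-2}}{y+i/\tau}\ .$$
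For $f\in H^\infty_+$, a direct calculation gives
$$[m,\widetilde B_u]f=-2m'L_uf+im''f-2iD[m,T_u]f\ .$$
Put $g:=({\rm Id}-\Pi)(uf)$, which is holomorphic in the lower half plane. Then
$$[m,T_u]f=-\Pi(mg)=-\frac{\tau^{-2}g(-i/\tau)}{y+i/\tau}\ ,$$
so that $\|D[m,T_u]f\|=C\tau^{-1/2}|g(-i/\tau)|$. This quantity is bounded by $C\|g\|$ and tends to $0$ with $\tau$. Consequently $[m,\widetilde B_u]f\to-2L_uf$ in $L^2$, with a bound by $C\|f\|_{H^1}$. For $f\in\mathcal C$, we let $\tau\to0$ in
$$W(t)^*mW(t)f=mf+\int_0^tW(t')^*[m,\widetilde B_{u(t')}]W(t')f\,dt'\ .$$
The right hand side converges in $L^2$ to $(y-2tL_{u_0})f$, while $mW(t)f$ converges pointwise to $yW(t)f$. The lemma follows.
\end{proof}

Two complements to Theorem \ref{formula} will be needed. The first one is a stability property.

\begin{lemma}\label{stab}
Let $|t|\geq1$, $0<\eta\leq1$, and
$$\A:=D-u_0-\frac{y-\overline z}{2t}\ .$$
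For every $f\in L^2(\R)$, there is a solution $k$ of \eqref{eig} such that
$$\|f-k\|\leq C|t|\eta^{-1}\big(\|\A f\|_++\|f\|_-\big)\ .$$
\end{lemma}

\begin{proof}
The operators $D$ and $y$ do not enlarge the spectrum, so $\|\A\Pi f\|_+\leq\|\A f\|_++\|u_0\|_{L^\infty}\|f\|_-$. For $g\in\mathcal C$, inequality \eqref{lower} gives
$$|\la\Pi f\vert(y-2tL_{u_0}-z)g\ra|=2|t|\,|\la\A\Pi f\vert g\ra|\leq\frac{2|t|}\eta\|\A\Pi f\|_+\|(y-2tL_{u_0}-z)g\|\ .$$
This bounds the distance from $\Pi f$ to the line of solutions.
\end{proof}

The second one allows us to pass from the Poisson integral to the values of $u$.

\begin{lemma}\label{apriori}
Let $n\geq0$ and $\gamma>0$. For all $t\in\R$, $x\in\R$, $0<\eta\leq1$, and all solutions $k$ of \eqref{eig},
$$\|k\|_{H^n}\leq C_{n,\gamma}\la t\ra^\gamma\eta^{-n-1}\|k\|\ ,\qquad\|\partial_x^nu(t)\|_{L^\infty}\leq C_{n,\gamma}\la t\ra^\gamma\ .$$
\end{lemma}

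\begin{proof}
Let $\vartheta$ be smooth, equal to $0$ for $\xi\leq1$ and to $1$ for $\xi\geq2$. Then
$$\big(y-\overline z-2t(D-u_0)\big)\vartheta(D)k=[y+2tu_0,\vartheta(D)]k=:g\ .$$
We have $[y,\vartheta(D)]=i\vartheta'(D)$. The kernel of $[u_0,\vartheta(D)]$ in Fourier variables is a multiple of $\hat u_0(\xi-\xi')(\vartheta(\xi')-\vartheta(\xi))$. It is bounded and rapidly decreasing in $(\xi,\xi')$, because $\xi\hat u_0\in\mathcal S$ and the kernel vanishes unless the segment between $\xi$ and $\xi'$ meets $[1,2]$. Hence $\|g\|_{H^N}\leq C_N\la t\ra\|k\|$ for every $N$.

Multiply $\vartheta(D)k$ and $g$ by $\exp(-i\int_0^yu_0)$, and call the results $h$ and $g_1$. Then $i\hat h'-(\overline z+2t\xi)\hat h=\hat g_1$. The homogeneous solution is not square integrable at $-\infty$, so
$$|\hat h(\xi)|\leq\int_{-\infty}^\xi e^{-\eta(\xi-\xi')}|\hat g_1(\xi')|\,d\xi'\ .$$
We infer $\|k\|_{H^N}\leq C_N\la t\ra\eta^{-N-1}\|k\|$. Interpolation with the $L^2$ norm, for $N$ large, gives the first estimate.

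Now take $z=x+i$ and write $u=u(t)$. Let us call a quantity \emph{tame} if it is $O(\la t\ra^\gamma)$ for every $\gamma>0$, uniformly in $x$. By Lemma \ref{W} and the first estimate, $\|L_u^jk_z\|$ is tame for every $j$. We have
$$u(y)=2\Re\big((y-\overline z)T_uk_z(y)\big)-u(t,z)\ .$$
For decaying $u$, this follows from $T_uk_z=(\Pi u+\overline{\Pi u(z)})k_z$, and the general case follows by truncation. Moreover $|u(t,z)|\leq C\|T_uk_z\|$ and $T_uk_z=Dk_z-L_uk_z$. Therefore
$$M_n:=\sup_x\|u\|_{H^n(x-1,x+1)}\leq C_n\big(1+\sup_x\|L_uk_z\|_{H^n}\big)\ .$$
In particular $M_0$ is tame. The Gagliardo--Nirenberg inequality on unit intervals gives $\|uf\|_{H^n}^2\leq C_nM_n^2\|f\|_{H^n}\|f\|_{H^{n+1}}$, whence
$$\|f\|_{H^{n+1}}\leq C_n\big(\|L_uf\|_{H^n}+(1+M_n^2)\|f\|_{H^n}\big)\ ,\qquad f\in H^\infty_+\ .$$
If $M_n$ is tame, iterating this inequality bounds $\|f\|_{H^{n+1}}$ by a tame multiple of $\sum_{j\leq n+1}\|L_u^jf\|$. Choosing $f=L_uk_z$ shows that $M_{n+1}$ is tame. We conclude by induction and Sobolev embedding.
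\end{proof}

\section{Generalized eigenfunctions of the Lax operator}\label{s:scatt}
Fix $v\in(0,a)$. All the bounds in this section are locally uniform in $v$, and all powers and logarithms are principal ones. Set
$$\mu:=-\tfrac12+i\kappa\ ,\quad w:=u_0-v\ ,\quad w_0:=b\one_{y<0}-v\one_{y>0}\ ,\quad q:=w-w_0\ .$$
The function $q$ is bounded and rapidly decreasing. The exponent $\mu$ satisfies $e^{-2i\pi\mu}=-b/v$, which means that
\begin{equation}\label{w0}
w_0(y)(y+i0)^\mu=-v\,(y-i0)^\mu\ .
\end{equation}
Choose a smooth real function $\chi$, equal to $1$ for $y\leq-1$ and to $0$ for $y\geq1$, and a number $s\in(\frac12,1)$. Put $L^{2,s}:=\la y\ra^{-s}L^2$ and $H^{1,s}:=\la y\ra^{-s}H^1$. Let $\mathcal X$ be the Banach space of the functions
$$\psi=A\,\chi e^{iby}+\Gamma\,(y+i)^\mu+\psi_2\ ,\qquad A,\Gamma\in\C\ ,\quad\psi_2\in H^{1,s}\ ,$$
whose spectrum lies in $[0,+\infty)$, with the norm $|A|+|\Gamma|+\|\psi_2\|_{H^{1,s}}$. We call $\psi\in\mathcal X$ a \emph{generalized eigenfunction} if $\|(D-w)\psi\|_+=0$. Formally, this reads $L_{u_0}\psi=-v\psi$.

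\begin{lemma}\label{jost}
There exists a unique generalized eigenfunction with $A=1$. Its coefficient $\Gamma=\Gamma(v)$ is continuous in $v$ and satisfies $2\pi v|\Gamma|^2=1$. The norm $\|\psi_2\|_{H^{1,s}}$ is locally bounded in $v$.
\end{lemma}

By uniqueness, this function does not depend on $s$. The proof rests on two facts.

\begin{lemma}\label{flux}
Every generalized eigenfunction satisfies $|A|^2=2\pi v|\Gamma|^2$, and it vanishes identically if $A=0$.
\end{lemma}

\begin{lemma}\label{sharp}
There exist $\psi^0\in\mathcal X$ with $A=1$, and a bounded linear map $R$ from $L^{2,2}$ to the subspace $\{A=0\}$ of $\mathcal X$, such that
$$\|(D-w_0)\psi^0\|_+=0\ ,\qquad\|(D-w_0)Rg-g\|_+=0\ .$$
\end{lemma}

Let us show how they imply Lemma \ref{jost}. Uniqueness and the value of $|\Gamma|$ follow from Lemma \ref{flux}. Multiplication by $q$ is compact from $\mathcal X$ to $L^{2,2}$. An element of the kernel of ${\rm Id}-Rq$ is a generalized eigenfunction with $A=0$, hence it is zero. By the Fredholm alternative, the equation $\psi=\psi^0+R(q\psi)$ has a solution, which is the required function. It satisfies
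$$\|\psi\|_{\mathcal X}\leq C(1+\|q\psi\|_{L^{2,2}})\ .$$
Suppose that these norms tend to infinity along a sequence $v_n\to v$. After normalization and extraction, the coefficients converge, the remainders converge weakly in $H^{1,s}$, and the products by $q$ converge strongly in $L^{2,2}$. The limit is a nonzero generalized eigenfunction with $A=0$, which contradicts Lemma \ref{flux}. So the norms are locally bounded. The same extraction, together with uniqueness, gives the continuity of $\Gamma$.\qed

\begin{proof}[Proof of Lemma \ref{flux}]
Set $\phi:=(D-w)\psi$, so that
\begin{equation}\label{current}
\partial_y|\psi|^2=-2\Im(\overline\psi\phi)\ .
\end{equation}
By \eqref{w0}, $\phi-v\Gamma(y-i)^\mu\in L^{2,s}$. Since $s>\frac12$, the only terms of $\overline\psi\phi$ which are not integrable are $v|\Gamma|^2(y-i)^{-1}$ and a multiple of $\chi e^{-iby}(y-i)^\mu$. Thus
$$\overline\psi\phi=\frac{v|\Gamma|^2}{y-i}+g_1+g_2'\ ,$$
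where $g_1\in L^1$ and $g_2$ is continuous and tends to $0$ at infinity. For $\tau>0$, the functions $\overline\psi/(1+i\tau y)$ and $\phi/(1+i\tau y)$ belong to $L^2$ and have their spectra in $(-\infty,0]$. So their product has integral zero, and so has $(y-i)^{-1}(1+i\tau y)^{-2}$. Letting $\tau\to0$, we find $\int g_1=0$. Integrating \eqref{current} over $\R$ now yields $-|A|^2=-2\pi v|\Gamma|^2$.

If $A=0$, then $\Gamma=0$, and $\psi,\phi\in L^{2,s}$. We conclude by a virial argument, in the spirit of \cite{Wu}. The function $y\overline\psi\phi$ is integrable, and the same regularization shows that its integral is zero. By \eqref{current}, $\|\psi\|^2=-\int y\,\partial_y|\psi|^2=0$.
\end{proof}

Before proving Lemma \ref{sharp}, we introduce a special function, which will also be used in the next sections. For $\zeta\in\C_+$, set
$$N(\zeta):=\exp\left(\frac1{2i\pi}\int_0^\infty\left[\frac{\log(1+b/\lambda)}{\lambda-\zeta}-\frac{\log(1+v/\lambda)}{\lambda+\zeta}\right]d\lambda\right)\ .$$
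Then $|N|\geq1$, and on the real line
\begin{equation}\label{modN}
|N(Y)|^2=1+\frac bY\quad(Y>0)\ ,\qquad|N(Y)|^2=1-\frac vY\quad(Y<0)\ .
\end{equation}
Differentiating and integrating by parts, we obtain
$$2i\pi\,\frac{N'(\zeta)}{N(\zeta)}=\frac{b\log(-\zeta/b)}{\zeta(\zeta+b)}+\frac{v\log(\zeta/v)}{\zeta(\zeta-v)}\ .$$
Hence $N$ extends holomorphically, without zeros, across $\R\setminus\{0\}$. In the closed upper half plane, it satisfies
\begin{equation}\label{asN}
\begin{aligned}
&N(\zeta)=\nu\,\zeta^\mu\big(1+e(\zeta)\big)\ ,\quad e(0)=0\ ,\quad e'(\zeta)=O(|\log|\zeta||)&&\text{as }\zeta\to0\ ,\\
&N(\zeta)\to1\ ,\qquad N'(\zeta)=O(|\zeta|^{-2}\log|\zeta|)&&\text{as }\zeta\to\infty\ .
\end{aligned}
\end{equation}
The constant $\nu$ depends continuously on $v$, and $|\nu|^2=b$ by \eqref{modN}.

\begin{proof}[Proof of Lemma \ref{sharp}]
In Fourier variables, the problem is a singular integral equation on a half line, which we solve by Carleman's method \cite{Mu}. Fix $p\in(1,2)$ so close to $2$ that $W^{1,p}(\R)\subset H^s(\R)$. Let $g\in L^{2,2}$, so that $\hat g\in H^2$. Suppose that $\Psi$ belongs to the $L^p$ Hardy class of the lower half plane, that $Z/(\xi+i)$ belongs to the $L^p$ Hardy class of the upper half plane, and that
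\begin{equation}\label{RH}
Z=(\xi-b)\Psi\quad(\xi<0)\ ,\qquad Z=(\xi+v)\Psi+\hat g\quad(\xi>0)\ .
\end{equation}
Define $\psi$ by
$$\hat\psi:=\frac Z{\xi-b+i0}-\Psi=\frac{n(\xi)}{\xi-b+i0}\ ,\qquad n:=\one_{\xi>0}(a\Psi+\hat g)\ .$$
The two terms in the middle expression are the Fourier transforms of the restrictions of $\psi$ to $y<0$ and to $y>0$. So the Fourier transform of $(D-w_0)\psi$ is $Z-(\xi+v)\Psi$, which equals $\hat g$ for $\xi>0$.

The Fourier transform of $\chi e^{iby}$ is $(\xi-b+i0)^{-1}$ times a Schwartz function with value $i$ at $b$. That of $(y+i)^\mu$ is a nonzero multiple of $\one_{\xi>0}\xi^{-1-\mu}e^{-\xi}$. Consequently $\psi\in\mathcal X$, with $A=-in(b)$, as soon as the following holds:
\begin{itemize}
\item[$(*)$] $n$ is of class $H^2$ near $b$, and belongs to $H^s(\R)$ after subtraction of a multiple of $\one_{\xi>0}(\xi-b)\xi^{-1-\mu}e^{-\xi}$.
\end{itemize}

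Put $M(\xi):=N(-\xi)$. It is holomorphic in the lower half plane, where $|M|\ge1$. By \eqref{modN}, $\xi|M|^2$ equals $\xi-b$ for $\xi<0$ and $\xi+v$ for $\xi>0$. For $g=0$, a solution of \eqref{RH} is therefore
$$\Psi=\frac1{\xi M}\ ,\qquad Z=\overline M\ .$$
Property $(*)$ follows from \eqref{asN}, since $\xi^{-1/2}\log\xi$ is in $L^p$ near $0$. As $n(b)\neq0$, normalizing this solution gives $\psi^0$.

Next assume $\hat g(0)=0$, and set $h:=\one_{\xi>0}\,\hat g/(\xi\overline M)$. By \eqref{asN}, $h\in W^{1,p}(\R)$, and $h$ is of class $H^2$ near $b$. The boundary values $h_\pm$ of its Cauchy integral satisfy $h_+-h_-=h$ and have the same two properties, by the theorem of M. Riesz and the pseudolocality of the Hilbert transform. Then
$$\Psi=\frac{h_-}M\ ,\qquad Z=\xi\overline Mh_+$$
solve \eqref{RH}. Moreover $\Psi\in W^{1,p}(\R)$ and $\Psi(0)=0$, so that $(*)$ holds, with norms bounded by $C\|\hat g\|_{H^2}$.

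To remove the restriction on $\hat g(0)$, choose $\psi_*\in\mathcal C\setminus\{0\}$ with $\hat\psi_*\geq0$. Then $g_*:=(D-w_0)\psi_*\in L^{2,2}$ and $\hat g_*(0)=-a\int_{-\infty}^0\psi_*\neq0$, so we can subtract a multiple of $g_*$ from $g$. Finally, we achieve $A=0$ by subtracting a multiple of $\psi^0$.
\end{proof}

\section{Proof of the asymptotics for the shock wave}\label{s:shock}
Fix a compact set $J\subset(0,a)$ and a small $\gamma>0$, and take $s=1-\gamma$. In this section and the next one, $|t|$ is large and
$$v\in J\ ,\qquad|t|^{-\gamma}\leq\eta\leq1\ ,\qquad z=2tv+i\eta\ ,\qquad\e:=\frac1{2t}\ .$$
In the estimates at fixed $(t,z)$, the notations $f\lesssim g$ and $f=O(g)$ mean $|f|\leq C_1|t|^{C_0\gamma}g$, where $C_0$ is an absolute constant and $C_1$ depends only on $\gamma$, $J$, $u_0$. The operator of Lemma \ref{stab} reads
$$\A=D-w-\e y-i\e\eta\ .$$
We write the generalized eigenfunction of Lemma \ref{jost} as $\psi=\psi_1+\psi_2$, with $\psi_1:=\chi e^{iby}+\Gamma(y+i)^\mu$. We also introduce
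$$E(y):=\exp\Big(iby+\frac{i\e y^2}2-\e\eta y\Big)\ ,\qquad\text{so that}\quad DE=(b+\e y+i\e\eta)E\ .$$
In the present section $\e>0$, and $Y:=\e y$. Notice that $f\mapsto\e^{-\mu}f(\e\,\cdot)$ is an isometry of $L^2(\R)$.

\subsection{An approximate eigenvector}
At the scale $Y$, the function $w+\e y$ becomes $Y+w_0(Y)$, which vanishes at $Y=-b$ and at $Y=v$. These two points will be described by the entire function
$$F(\zeta):=-\frac i\e\int_0^{\infty e^{-i\pi/4}}\exp\Big(i\xi\zeta-\frac{i\xi^2}{2\e}\Big)\,d\xi\ .$$
Set $F_1(y):=F(y+b/\e+i\eta)$ and $F_2(y):=F(y-v/\e+i\eta)$. For $\Im\zeta>0$, the contour can be rotated to $(0,+\infty)$. Hence $F_j\in H^\infty_+$, $|F_j|\leq(\e\eta)^{-1}$, and
\begin{equation}\label{Fode}
\begin{gathered}
|\hat F_j|=2\pi\e^{-1}e^{-\eta\xi}\one_{\xi>0}\ ,\\
(D-Y-b-i\e\eta)F_1=(D-Y+v-i\e\eta)F_2=-1\ .
\end{gathered}
\end{equation}
On the original contour, the Gaussian factor is $1+O(|\xi|^2/\e)$. This gives $F(\zeta)=(\e\zeta)^{-1}+O(\e^{-2}|\zeta|^{-3})$ for $\Re\zeta\leq-2$, $|\Im\zeta|\leq1$. In addition, $F(\zeta)+F(-\zeta)=e^{-3i\pi/4}\sqrt{2\pi/\e}\;e^{i\e\zeta^2/2}$. Therefore
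\begin{equation}\label{Fas}
\begin{aligned}
F_1&=c_0E+\frac1{Y+b}+O\Big(\frac\e{(Y+b)^2}\Big)&&\text{for }Y\geq-b/2\ ,\\
F_2&=\frac1{Y-v}+O\Big(\frac\e{(Y-v)^2}\Big)&&\text{for }Y\leq v/2\ ,
\end{aligned}
\end{equation}
where
$$c_0:=\sqrt{2\pi/\e}\;e^{-b\eta}\exp i\Big(tb^2-\frac{3\pi}4-\frac{\e\eta^2}2\Big)\ .$$

Let $P$ be the affine function such that
\begin{equation}\label{P}
P(0)=-\frac{bv\,\Gamma}\nu\ ,\qquad P(-b)=-\frac{a\,\e^\mu}{c_0N(-b)}\ .
\end{equation}
Its coefficients are bounded. We define $K$, and its part $K_0$ without poles, by
$$K(\zeta):=\frac{P(\zeta)N(\zeta)}{(\zeta+b)(\zeta-v)}=K_0(\zeta)+\frac\alpha{\zeta+b}+\frac\beta{\zeta-v}\ ,$$
$$\alpha:=-\frac{P(-b)N(-b)}a\ ,\qquad\beta:=\frac{P(v)N(v)}a\ .$$
By \eqref{modN}, $K$ solves the Wiener--Hopf problem
\begin{equation}\label{WH}
(Y+w_0(Y))K(Y)=\frac{P(Y)}{Y\,\overline{N(Y)}}\ ,
\end{equation}
whose right hand side extends holomorphically to the lower half plane. Conditions \eqref{P} match $K$ with $\psi$. Indeed, together with \eqref{asN}, they give
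\begin{equation}\label{match}
K(\zeta)-\Gamma\zeta^\mu=O\big(|\zeta|^{1/2}|\log|\zeta||\big)\ \text{ as }\zeta\to0\ ,\qquad\e^{-\mu}\alpha c_0=1\ .
\end{equation}
Set $K_1:=K_0-\Gamma\zeta^\mu$. By \eqref{asN}, in the strip $0\le\Im\zeta\le1$ we have $|K_0|\leq C|\zeta|^{-1/2}\la\zeta\ra^{-1/2}$ and
$$|K_1'|+|(\zeta K_0)'|\leq C|\zeta|^{-1/2}\la\zeta\ra^{-1}\big(1+\log_+(1/|\zeta|)\big)\ .$$
Hence, for $0<\tau\leq\frac12$,
\begin{equation}\label{Kb}
\|K_0(\cdot+i\tau)\|+\|K_1'(\cdot+i\tau)\|+\|(\zeta K_0)'(\cdot+i\tau)\|\leq C|\log\tau|^{3/2}\ .
\end{equation}
Our approximate eigenvector is
\begin{equation}\label{ktilde}
\begin{aligned}
\tilde k&:=k_1+\chi(|\e y|-2)\,\psi_2\ ,\\
k_1&:=\e^{-\mu}\big(K_0(Y+i\e)+\alpha F_1+\beta F_2\big)+(\chi-1)E\ .
\end{aligned}
\end{equation}

\begin{lemma}\label{quasi}
We have $\|\tilde k\|_-+\|\A\tilde k\|_+\lesssim\e$ and $\|q\tilde k\|\lesssim1$.
\end{lemma}

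This lemma is proved in \S\ref{ss:quasi}. We first use it to establish Theorem \ref{shock}.

\subsection{The pointwise asymptotics}\label{ss:point}
Set $f_1:=\e^{-\mu}\alpha F_1$, $f_2:=\e^{-\mu}\beta F_2$ and $\sigma:=e^{-b\eta}$. We use \eqref{Fas}, the differential equations in \eqref{Fode} to estimate derivatives, \eqref{match} and \eqref{Kb}. They show that, up to errors whose $H^1$ norm on the relevant half line is $O(1)$,
$$\tilde k=f_1\ \text{ and }\ f_2=0\ \text{ on }y<0\ ,\qquad\tilde k=f_2\ \text{ and }\ f_1=E\ \text{ on }y>0\ .$$
The main terms have $H^1$ norms $O(\e^{-1/2})$. By \eqref{Fode},
$$\|f_1\|^2=\frac{\pi|\alpha|^2}{\e\eta}\ ,\qquad\|f_2\|^2=\frac{\pi|\beta|^2}{\e\eta}\ ,\qquad\Big\la\Big(\frac1{2\eta}-D\Big)f_j\,\Big\vert\,f_j\Big\ra=0\ .$$
By \eqref{match}, $2\pi|\alpha|^2\sigma^2=1$. Thus
$$\int_0^\infty|E|^2=\frac{\pi|\alpha|^2\sigma^2}{\e\eta}\ ,\qquad\int_0^\infty\overline E\Big(\frac1{2\eta}-D\Big)E=-b\int_0^\infty|E|^2+O(1)\ .$$
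Let $\mathcal H:=\frac1{2\eta}-D+u_0$. Since $u_0=a\one_{y<0}+q$ and $\|q\tilde k\|\lesssim1$, we obtain
\begin{align*}
\|\tilde k\|^2&=\frac\pi{\e\eta}\Big(|\alpha|^2(1-\sigma^2)+|\beta|^2\Big)+O(\e^{-1/2})\ ,\\
\la\mathcal H\tilde k\vert\tilde k\ra&=\frac\pi{\e\eta}\,|\alpha|^2\Big(b\sigma^2+a(1-\sigma^2)\Big)+O(\e^{-1/2})\ .
\end{align*}

Introduce $\omega:=P(0)/P(-b)$. By \eqref{P}, \eqref{modN} and Lemma \ref{jost},
$$\omega=\frac{bv\,\Gamma N(-b)}{a\nu}\,c_0\,\e^{-\mu}=r\sigma\exp i\Big(\Theta(t,v)-\frac{\e\eta^2}2\Big)\ ,$$
provided that we define $\delta$ as a continuous determination of
\begin{equation}\label{delta}
\delta(v):=\arg\frac{\Gamma(v)N(-b)}\nu+\kappa\log2-\frac{3\pi}4\ .
\end{equation}
Since $P$ is affine, $P(v)/P(-b)=(a\omega-v)/b$. Hence \eqref{modN} gives $|\beta/\alpha|^2=|a\omega-v|^2/(bv)$. Using $a|\omega|^2=v\sigma^2$, we find
$$1-\sigma^2+\Big|\frac\beta\alpha\Big|^2=\frac ab|1-\omega|^2\ ,\qquad b\sigma^2+a(1-\sigma^2)=a(1-|\omega|^2)\ .$$
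As $|\omega|\leq r$ stays away from $1$, we have in particular $\|\tilde k\|^2\geq c/\e$ with $c>0$.

Lemmas \ref{stab} and \ref{quasi} provide a solution $k$ of \eqref{eig} with $\|k-\tilde k\|\lesssim1$. By Lemma \ref{apriori}, $\|k\|_{H^1}\lesssim\e^{-1/2}$. Since $\mathcal H$ is symmetric,
$$|\la\mathcal Hk\vert k\ra-\la\mathcal H\tilde k\vert\tilde k\ra|\leq\|k-\tilde k\|\big(\|\mathcal Hk\|+\|\mathcal H\tilde k\|\big)\lesssim\e^{-1/2}\ .$$
Theorem \ref{formula} states that $u(t,z)=\la\mathcal Hk\vert k\ra/\|k\|^2$. We conclude that
\begin{equation}\label{poisson}
u(t,2tv+i\eta)=b\,\frac{1-r^2e^{-2b\eta}}{|1-re^{-b\eta}e^{i\Theta(t,v)}|^2}+O(\e^{1/2})\ .
\end{equation}

It remains to reach $\eta=0$. For fixed $(t,v)$ and $0\leq\eta\leq1$, denote by $d(\eta)$ the difference between the left hand side and the main term in \eqref{poisson}. Let $n\geq1/\gamma$ be an even integer. Since the Poisson integral is harmonic, $|\partial_\eta^nu(t,z)|\leq\|\partial_x^nu(t)\|_{L^\infty}$. So $d^{(n)}=O(1)$ by Lemma \ref{apriori}. With $\eta_0:=|t|^{-\gamma}$, the formula for the $n$-th finite difference gives
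$$|d(0)|\leq\sum_{j=1}^n\binom nj|d(j\eta_0)|+\eta_0^n\sup|d^{(n)}|\lesssim|t|^{-1/2}\ .$$
Since $\gamma$ is arbitrarily small, this proves assertion (i).\qed

\subsection{The mean square asymptotics}
Choose a smooth function $\rho(v)$ with $\rho'$ compactly supported in $(0,a)$, $\rho(0)=a$ and $\rho(a)=0$, and consider
$$I(t):=\frac12\int_\R\Big(u(t,x)-\rho\Big(\frac x{2t}\Big)\Big)^2dx=t\int_\R\big(u(t,2tv)-\rho(v)\big)^2\,dv\ .$$
In $I'(t)$, the dispersive term equals $\int(u-\rho)\,\partial_x|D|[\rho(x/2t)]\,dx$, because $\partial_x|D|$ is antisymmetric. This term tends to $0$, by Lemma \ref{apriori} and because $|D|\rho'\in L^1$. Integrating the other terms by parts, we get
$$I'(t)=-\frac{a^3}3+\int_0^a\rho'(v)\big(2v(u-\rho)-u^2\big)\,dv+o(1)\ ,\qquad u=u(t,2tv)\ .$$
The averages of $Q$ and $Q^2$ with respect to $\theta$ are $a-v$ and $a^2-v^2$. By (i), the continuity of $\delta$ and the Riemann--Lebesgue lemma, these are the weak limits of $u$ and $u^2$ on compact subsets of $(0,a)$. Therefore $I'(t)$, and hence $I(t)/t$, converges to
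$$-\frac{a^3}3-\int_0^a\rho'\big((a-v)^2+2v\rho\big)\,dv=\int_0^a\big(a^2-v^2-2\rho\,(a-v)+\rho^2\big)\,dv\ .$$
The last integrand is the weak limit of $(u-\rho)^2$ inside $(0,a)$. Consequently, for small $\tau>0$,
$$\limsup_{t\to+\infty}\int_{v\notin[\tau,a-\tau]}(u-\rho)^2\,dv\leq C\tau\ .$$
Outside $(0,a)$ we have $\rho=u^{\rm GP}$, and everywhere $0\leq u^{\rm GP}\leq4a$. Using (i) on $[\tau,a-\tau]$ and letting $\tau\to0$, we obtain assertion (ii).\qed

\subsection{Proof of Lemma \ref{quasi}}\label{ss:quasi}
We start with an estimate which holds for both signs of $\e$. Set $\chi_*:=\chi-1$ if $\e>0$, and $\chi_*:=\chi$ if $\e<0$. We claim that
\begin{equation}\label{wave}
\|\chi_*E-\chi e^{iby}\|_-\lesssim|\e|\ .
\end{equation}
Let $\xi<0$ and $\Lambda:=b-\xi+\e y+i\e\eta$. On the support of $\chi_*$, we have $|E|\leq2$ and $|\Lambda|\geq(b-\xi+|\e y|)/2$. Since $D(Ee^{-i\xi y})=\Lambda Ee^{-i\xi y}$,
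$$\widehat{\chi_*E}(\xi)=i\int Ee^{-i\xi y}\Big(\frac{\chi'}\Lambda-\frac{\e\chi_*}{\Lambda^2}\Big)\,dy\ .$$
The first term equals $\widehat{\chi e^{iby}}(\xi)+O(|\e|/(b-\xi))$. One more integration by parts shows that the second term is $O(|\e|/(b-\xi)^3)$. This proves \eqref{wave}.

Next, we dispose of $\psi_2$. Since $\psi_2$ is bounded in $H^{1,s}$ with $s=1-\gamma$,
$$\big\|(1-\chi(|\e y|-2))\psi_2\big\|_{H^1}+\big\|\e(y+i\eta)\chi(|\e y|-2)\psi_2\big\|\lesssim|\e|\ .$$
As $\|\psi\|_-=\|(D-w)\psi\|_+=0$, the lemma reduces to the three estimates
\begin{equation}\label{three}
\|k_1-\psi_1\|_-\lesssim|\e|\ ,\quad\|q(k_1-\psi_1)\|\lesssim|\e|\ ,\quad\|\A_0k_1-(D-w_0)\psi_1\|_+\lesssim|\e|\ ,
\end{equation}
where $\A_0:=\A+q$ is the operator associated with the sharp step.

The first estimate is \eqref{wave}, because all the other terms of $k_1-\psi_1$ have their spectra in $[0,+\infty)$. For the second one, \eqref{Fas} and \eqref{match} give, for $|Y|\leq\min(b,v)/2$,
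$$k_1-\psi_1=\chi\,(E-e^{iby})+\e^{-\mu}(K-\Gamma\zeta^\mu)\big\vert_{\zeta=Y+i\e}+O(\e^{3/2})=O(\e\la y\ra^2)\ .$$
Elsewhere $k_1-\psi_1=O(\e^{-1})$, and the rapid decay of $q$ gives the estimate.

We come to the third estimate. By \eqref{Fode},
$$\A_0F_1=-1+a\one_{y>0}F_1\ ,\qquad\A_0F_2=-1-a\one_{y<0}F_2\ ,$$
$$\A_0\big((\chi-1)E\big)=\big(D\chi+a\one_{y>0}(\chi-1)\big)E\ .$$
We insert \eqref{Fas} into these formulae. Since $\e^{-\mu}\alpha c_0=1$, the terms of $\A_0k_1$ which contain $E$ add up to $(D\chi+a\one_{y>0}\chi)E$. This function is supported in $[-1,1]$, and differs from $(D-w_0)(\chi e^{iby})$ by $O(\e)$. The remainders in \eqref{Fas} contribute $O(\e)$ in $L^2$. Hence, up to $O(\e)$ in $L^2$,
$$\A_0k_1-(D-w_0)\psi_1=\e^{-\mu}\Phi_\e(\e y)\ ,$$
where
\begin{align*}
\Phi_\e(Y):={}&-i\e K_1'(Y+i\e)-w_0K_1(Y+i\e)-(Y+i\e\eta)K_0(Y+i\e)\\
&-\alpha-\beta+\frac{a\alpha\one_{Y>0}}{Y+b}-\frac{a\beta\one_{Y<0}}{Y-v}\ .
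\end{align*}
Let $\Phi_0$ be obtained by setting $\e=0$ in this expression, without changing $K$. Integrating \eqref{Kb} over $0<\tau<\e$, we get $\|\Phi_\e-\Phi_0\|\lesssim\e$. Now
$$Y+w_0=Y+b-a\one_{Y>0}=Y-v+a\one_{Y<0}\ .$$
Together with \eqref{WH} and \eqref{w0}, this yields
$$\Phi_0=-(Y+w_0)K+w_0\Gamma(Y+i0)^\mu=-\frac{P(Y)}{Y\,\overline{N(Y)}}-v\Gamma(Y-i0)^\mu\ .$$
This function is locally integrable, and extends holomorphically to the lower half plane, where it is $O(1+|\zeta|^{-1/2})$. So $\|\Phi_0\|_+=0$, and the third estimate in \eqref{three} follows. This completes the proof of Lemma \ref{quasi} and of Theorem \ref{shock}.\qed

\section{Proof of the asymptotics for the rarefaction wave}\label{s:fan}
Now $\e<0$, and we set $Y:=|\e|y$. The function $w+\e y$ becomes $w_0(Y)-Y$, which does not vanish. Thus the functions $F_j$ are not needed. By \eqref{modN}, $w_0(Y)-Y=-Y|N(-Y)|^2$, and we take
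$$K(\zeta):=\frac c{\zeta\,\overline{N(-\overline\zeta)}}\ ,\qquad\text{so that}\quad(w_0(Y)-Y)K(Y)=-cN(-Y)\ .$$
The function $K$ is holomorphic in $\C_+$. Since $-1-\overline\mu=\mu$, we can choose the constant $c$ so that $K(\zeta)\sim\Gamma\zeta^\mu$ at $0$. By \eqref{asN}, the first property in \eqref{match} and the bounds \eqref{Kb} then hold with $K_0:=K$ and $K_1:=K-\Gamma\zeta^\mu$. Define $\tilde k$ by the first line of \eqref{ktilde}, with
$$k_1:=|\e|^{-\mu}K(Y+i|\e|)+\chi E\ .$$

Let us check \eqref{three}. The first estimate is \eqref{wave}. The second one follows from
$$k_1-\psi_1=\chi\,(E-e^{iby})+|\e|^{-\mu}K_1(Y+i|\e|)=O(|\e|\la y\ra^2)\ ,\qquad|Y|\le1\ ,$$
and from the rapid decay of $q$. For the third one, we have $\A_0(\chi E)=(D\chi+a\one_{y>0}\chi)E$. Using \eqref{Kb} as before, we find that $\A_0k_1-(D-w_0)\psi_1$ equals $|\e|^{-\mu}\Phi_0(Y)$ up to $O(|\e|)$ in $L^2$, where
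$$\Phi_0:=YK-w_0K_1=cN(-Y)-v\Gamma(Y-i0)^\mu\ .$$
Again $\|\Phi_0\|_+=0$. So the conclusion of Lemma \ref{quasi} holds, with $|\e|$ in place of $\e$.

Here $\|\tilde k-\chi E\|_{H^1}\lesssim1$. On $y<0$, we have $|E|^2=e^{-2\eta|Y|}$ and $(D-a)E=(|Y|-v+i\e\eta)E$. Therefore
$$\|\tilde k\|^2=\frac1{2|\e|\eta}+O(|\e|^{-1/2})\ ,\qquad\la\mathcal H\tilde k\vert\tilde k\ra=\frac v{2|\e|\eta}+O(|\e|^{-1/2})\ .$$
As in \S\ref{ss:point}, Lemmas \ref{stab}, \ref{apriori} and Theorem \ref{formula} give $u(t,2tv+i\eta)=v+O(|\e|^{1/2})$, and the finite difference argument extends this estimate to $\eta=0$. Theorem \ref{fan} is proved.\qed

\section{Final remarks}\label{s:final}
Outside the compact subsets of $0<v<a$, Theorem \ref{shock} describes the solution only in mean square. It cannot be expected to hold uniformly on the line in this form, since an eigenvalue of $L_{u_0}$ below $-a$ should produce a soliton ahead of the shock wave, and such a soliton is invisible in (ii).

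Our constants also deteriorate at the edges $v=0$ and $v=a$, where $\kappa$ is infinite. A pointwise description of these transition regions would require the behaviour of $\Gamma$ at the two thresholds of the Lax operator. We have not studied this question.

Finally, the smoothness of $u_0$ is used in an essential way in Lemma \ref{apriori}, so that the discontinuous datum $a\one_{x<0}$ is not covered by our theorems, although its generalized eigenfunction $\psi^0$ is explicit.

\end{document}
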